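\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Qb}{\bar{\QQ}}
\newcommand{\Fb}{\bar{\mathbb{F}}_p}
\newcommand{\Sb}{\bar{S}}
\newcommand{\Kb}{\bar{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fI}{\mathfrak{I}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
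\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[The locus of relations]{The locus of relations in a family of algebraic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the non-vanishing theorems of Griffiths and Ceresa hold on Zariski-open
sets, for hypersurface sections of dimension at least five and for curves of genus at
least nine. Both follow from a specialization theorem for Chow groups and Griffiths
groups over a base of any dimension.
\end{abstract}
\maketitle

\section{Introduction}

Normal functions detect algebraic cycles on the very general member of a family, that
is, outside countably many subvarieties of the base. We show that a single subvariety
is enough when the Hodge numbers are large compared with the dimension of the base.

\begin{thm}\label{thm:main}
Let $\pi\colon X\to S$ be a smooth projective family over a smooth irreducible variety
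of dimension $d$. Let $\zeta_1,\dots,\zeta_r$ be cycles of codimension $n$ on $X$ that
are homologically trivial on the fibers. Suppose that all of these are defined over
$\Qb$. Let $H'$ be a quotient of the variation of Hodge structure
$R^{2n-1}\pi_*\QQ(n)$ such that
\begin{enumerate}
\item[(a)] the connected monodromy group of $H'$ is almost simple and acts absolutely
irreducibly, and the period map of $H'$ is generically an immersion;
\item[(b)] the normal functions $\nu_1,\dots,\nu_r$ of the cycles, projected to $H'$,
are linearly independent over $\ZZ$.
\end{enumerate}
If $\rk(H'/F^0)\geq 3d+r$, there is a dense Zariski-open subset of $S$ over every
complex point $s$ of which the cycles are linearly independent in $\CH^n(X_s)$. If
$\rk(H'/F^{-1})\geq 3d+r$, the same holds modulo algebraic equivalence.
\end{thm}

Two classical theorems on very general fibers, due to Griffiths \cite{Gri} and Ceresa
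\cite{Ce}, can therefore be strengthened.

\begin{cor}\label{cor:Griffiths}
Let $M$ be a smooth projective variety of dimension $2n\geq4$ over $\Qb$, with an ample
line bundle $L$. Take cycles of codimension $n$ on $M$ whose cohomology classes are
primitive and linearly independent. For $a\gg0$, their restrictions are linearly
independent in the Chow group of every member of a dense Zariski-open subset of $|aL|$.
If $n\geq3$, the same holds modulo algebraic equivalence.
\end{cor}

\begin{cor}\label{cor:Ceresa}
For $g\geq9$, the Ceresa cycle has infinite order modulo algebraic equivalence for every
curve in a dense Zariski-open subset of $\mathcal{M}_g$.
\end{cor}

Recall that the normal function of a family of homologically trivial cycles is an
admissible extension of $\ZZ(0)$ by a variation of weight $-1$. A relation in
$\CH^n(X_s)$ puts $s$ in the zero locus of some $\sum a_i\nu_i$. Each of these loci is
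algebraic, by the theorem of Brosnan and Pearlstein that underlies the mixed version
\cite{BPS} of the theorem of Cattani, Deligne, and Kaplan \cite{CDK}. In our situation,
Klingler's mixed Zilber--Pink conjecture \cite{Kl} predicts that their union is not
Zariski dense. The components of positive dimension are understood, through work of
Baldi and Urbanik \cite{BU}, Kerr and Tayou \cite{KT}, Gao and Zhang \cite{GZ2}, and
Hain \cite{Ha}. The difficulty lies with the isolated points.

When the intermediate Jacobians form an abelian scheme, isolated torsion points are
controlled by the relative Manin--Mumford theorem of Masser and Zannier \cite{MZ} and Gao
and Habegger \cite{GH}. It has been applied to special families of Ceresa cycles
\cite{BDDS}. For the Ceresa cycle over an open subset of $\mathcal{M}_g$, Gao and Zhang
\cite{GZ1} bound the height of the torsion points, though not their degree. Our proof
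uses neither heights nor an algebraic structure on the intermediate Jacobians.

Theorem~\ref{thm:main} falls short of Klingler's conjecture. We use the Galois action on
cycles, and so prove nothing about points where only the complex Abel--Jacobi invariant
vanishes. The factor $3$ comes from our treatment of the boundary and should not be
sharp. The rank condition excludes algebraic equivalence on threefold sections.

We deduce the theorem from a $p$-adic count, Theorem~\ref{thm:count}. Outside a fixed
subvariety, a relation holds at no more than $p^A$ points of $S(\Qb_p)$ with ramification
index at most $p^\kappa$, once $p$ is large in terms of $\kappa$. The exponent $A$ does
not depend on $\kappa$. An algebraic point of large degree is then ruled out by
\emph{choosing the prime after the point}, near the $(A+1)$-st root of its degree.

The $p$-adic approach to unlikely intersections goes back to Coleman \cite{Co} and Buium
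\cite{Bu}. It has been developed by Dogra, Pandit, and Saha \cite{Do,DP,DS}, and is
combined with Ax--Schanuel theorems in \cite{Do,LV}. We also borrow Ax's argument with
invariant differentials \cite{Ax}, auxiliary polynomials along formal leaves as in
\cite{Bo}, and the use of Frobenius in an ultraproduct as in \cite{Hr}.

\section{Atypical intersections}

We are free to shrink $S$ or to replace it by a generically finite cover. The cohomology
of the complement of the supports of the cycles then contains an admissible variation
\[
0\longrightarrow H\longrightarrow V\longrightarrow\QQ^r\longrightarrow0,
\qquad H=R^{2n-1}\pi_*\QQ(n),
\]
whose extension class is given by the normal functions. The same letters denote the
algebraic flat bundles, and $b=\rk V$. For rational equivalence put $F=F^0V$ and
$h=\rk(H'/F^0)$. For algebraic equivalence put $F=F^{-1}V$ and $h=\rk(H'/F^{-1})$. Thus
$h\geq3d+r$. We descend to a number field and regard $S$ as a scheme over $\QQ$.

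Let $s\in S(\CC)$, let $O\subseteq V_s\times\Aff^\delta$ be a closed subvariety of degree
at most $\delta$, and let $(v,\tau)\in O$ with $v\in F_s\setminus H_s$. Write $\fI$ for
the germ at $(s,v,\tau)$ of the set of $(s',v',\tau')\in S\times O$ such that the
parallel transport of $v'$ to $s'$ lies in $F_{s'}$.

\begin{prop}\label{prop:Z}
For each $\delta$ there is a nowhere dense closed subset $Z\subset S$, defined over
$\QQ$, with the following property. If $s\notin Z$, every component of $\fI$ on which
$s'$ is not constant has dimension at most $\dim O+d-h$.
\end{prop}

\begin{proof}
Work first on the given component of $S_\CC$. Let $V'$ be the push-out of $V$ to $H'$,
and $G_0$ the connected monodromy group of $H'$. Let $\mathcal{N}$ be the union of the
Hodge locus of $H'$, the locus where its period map is not an immersion, and the zero
loci of the nonzero combinations $\sum a_i\nu_i$. By \cite{CDK,BPS} this is a countable
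union of proper subvarieties.

Let $Y\not\subseteq\mathcal{N}$ be irreducible of positive dimension. The connected
monodromy group of $H'|_Y$ is nontrivial, and normal in $G_0$ by \cite{An}, so it equals
$G_0$. That of $V'|_Y$ is an extension of $G_0$ by $\Hom(\QQ^r/\Lambda,H'_s)$ for some
subspace $\Lambda$. By the Levi decomposition, each $a\in\Lambda$ has an invariant
rational lift to $V'$. This is a Hodge class by the theorem of the fixed part, so
$\sum a_i\nu_i$ is torsion on $Y$. Hence $\Lambda=0$, and the group is
$G=G_0\ltimes\Hom(\QQ^r,H'_s)$, the same as on $S$.

We use the Ax--Schanuel theorem of \cite{BCFN} and \cite[Theorem~1.3]{BT}. It says that
if a subvariety of the $G$-torsor of flat frames meets a leaf in a component of
codimension less than $\dim G$ in that subvariety, then the projection of the component
lies in a subvariety with smaller monodromy. Apply it over the product of $S$ with the
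affine space containing $O$. Since $G$ contains the translations by $H'_s$, the tuples
$(s',g,v',\tau')$ with $(v',\tau')\in O$ and $gv'$ in the image of $F$ form a variety of
dimension at most $d+\dim G+\dim O-h$. This gives the asserted bound for
$s\notin\mathcal{N}$.

Now consider the data $(s,O,v,\tau)$ for which $(v,\tau)$ is isolated in
$O\cap(F_s\times\Aff^\delta)$ and $\dim\fI>\max(0,\dim O+d-h)$. They form a
constructible set. Indeed, $\dim\fI\geq j$ means that for all $i$ the $i$-th
infinitesimal neighborhood has length at least $\binom{i+j}{j}$, and these conditions are
closed. The image of this set in $S$ lies in $\mathcal{N}$, so its closure $Z$ is
nowhere dense. The construction commutes with $\Aut(\CC)$, which deals with the other
components and defines $Z$ over $\QQ$.

Suppose that a component of $\fI$ violates the bound. At a general point of it, cut $O$
by as many general hyperplanes as the dimension of the fiber over $S$. The resulting data
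lie in the constructible set. So the component projects into $Z$, and $s\in Z$.
\end{proof}

Below, $O$ is always obtained by a bounded number of algebraic operations from linear
subspaces, or from orbits of groups of bounded matrix size that are generated by
unipotent subgroups. Such a group is a product of boundedly many one-parameter unipotent
subgroups, and so has bounded degree. We fix a $\delta$ large enough for all these uses,
and with it $Z$.

We also need frames near the boundary. Blow up the supports of the cycles. By semistable
reduction \cite[Theorem~4.7 and the remarks after it]{ALT} we may assume that the
resulting pair has a modification that is semistable over a smooth projective
$\Sb\supseteq S$ with simple normal crossing boundary. Then $V$ extends to $\Sb$ with
nilpotent residues. Cover $\Sb$ by finitely many affine charts on which $V$ is free, with
\'etale coordinates $t$ adapted to the boundary.

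In a chart, let $D_I$ be the stratum on which exactly the boundary coordinates $t_i$,
$i\in I$, vanish. The bundle $V|_{D_I}$ has a flat connection given by the remaining
$\partial/\partial t_j$, and it underlies an admissible variation \cite{Ka}. For
$y\in D_I$ let $-N_i(y)$ be the residues, and put
$U_y=\{\exp\sum_{i\in I}\lambda_iN_i(y)\}$, a group of dimension at most $d$. There is a
unique power series $T(y,s)\colon V_y\to V_s$ in $x=t(s)-t(y)$, with constant term $1$,
such that $T(y,s)\prod_{i\in I}x_i^{N_i(y)}$ is flat. The usual recursion shows that the
coefficient of $x^\alpha$ is a polynomial of degree $O(|\alpha|)$ on $D_I$. Away from
finitely many primes its denominator divides $(c|\alpha|)!$ for a constant $c$. If
$I\subseteq I_0$ and $y\in D_I$ is near $o\in D_{I_0}$, uniqueness gives
\begin{equation}\label{eq:cocycle}
T(o,s)=T(y,s)T(o,y),\qquad N_i(y)T(o,y)=T(o,y)N_i(o)\quad(i\in I).
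\end{equation}

\begin{cor}\label{cor:rank}
Let $\cK$ be an algebraically closed field of characteristic zero, and $\cD$ the
$\cK$-span of finitely many commuting derivations. Let $y\in D_I$ and
$O\subseteq V_y\times\Aff^\delta$ be defined over the constants, with $O$ of degree at
most $\delta$ and stable under $U_y$. Let $s\in(S\setminus Z)(\cK)$, and let
$T\colon V_y\to V_s$ be an isomorphism satisfying the differential equation of $T(y,s)$.
Suppose that $(v,\tau)\in O(\cK)$, that $Tv\in F_s\setminus H_s$, and that $\cD s\neq0$.
Then the map $\partial\mapsto(\partial s,\partial\tau)$ on $\cD$ has rank at most
$\dim O+d-h$.
\end{cor}

\begin{proof}
Expand everything in Taylor series along the derivations, in formal variables $z$, and
put $\ell_i=\log(x_i(z)/x_i)$. Then $T(z)v(z)$ is the parallel transport of
$T\exp(-\sum\ell_iN_i(y))v(z)$. This gives a formal map, of at least the stated rank, to
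the germ $\fI$ attached to $s$ and $TO$. That germ is defined over a finitely generated
field, which we embed in $\CC$. Now apply Proposition~\ref{prop:Z}.
\end{proof}

\section{Frobenius}

For a large prime $p$, let $W=W(\Fb)$ and $K=W[1/p]$, with $\ord p=1$. Let $\sigma$ be an
automorphism of $\Kb$ extending the Frobenius of $K$. On each chart we lift Frobenius by
$\varphi(t)=t^p$. A point $s\in S(\Kb)$ has a reduction $\bar s$ in some $D_I(\Fb)$, with
Teichm\"uller lift $[\bar s]$. Put $N_s=\sum_{i\in I}\ord t_i(s)\,N_i([\bar s])$.

\begin{prop}\label{prop:cris}
There is a constant $c$ such that the following hold for all large $p$.
\begin{enumerate}
\item On the $p$-adic completion of each chart there is a horizontal isomorphism
$\Phi\colon\varphi^*V\to V$ over $\QQ_p$ that preserves $H$, with $p^c\Phi^{\pm1}$
integral. On overlaps these differ by parallel transport.
\item If the cycles are dependent at $s\in S(\Qb_p)$, there is a vector
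$v\in V_{[\bar s]}\setminus H_{[\bar s]}$, defined over $\QQ_p^{\mathrm{ur}}$, such that
\begin{equation}\label{eq:special}
\Phi\sigma v=v,\qquad N_sv=0,\qquad T([\bar s],s)\,U_{[\bar s]}v\cap F_s\neq\emptyset.
\end{equation}
\item No nonzero vector of $H_{[\bar s]}\cap\ker N_s$ is fixed by a power of the
linearized Frobenius.
\end{enumerate}
\end{prop}

\begin{proof}
The bundle $V$ is a subobject of the logarithmic de Rham cohomology of a semistable
family. For large $p$ the latter is a logarithmic Fontaine--Faltings module
\cite[Theorem~6.2]{Fa}, and strong divisibility gives (1).

For $s\in S(L)$, the pull-back of the family to $\cO_L$ is proper and log smooth with
reduced special fiber. By base change, its Hyodo--Kato cohomology \cite{HK} is the fiber
at $[\bar s]$, with Frobenius $\Phi\sigma$ and monodromy proportional to $N_s$. The
Hyodo--Kato isomorphism is the flat frame $T([\bar s],s)\exp\sum\log t_i(s)N_i$, for a
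branch of the logarithm. The semistable comparison theorem, in the generality of
\cite{Be}, identifies these data with $D_{\mathrm{st}}$ of \'etale cohomology. It
respects the subobject $V$ by functoriality and compatibility with cycle classes.

The \'etale realization of $V_s$ represents the $p$-adic Abel--Jacobi classes
\cite[\S9]{Ja}. A relation in the Chow group thus gives a map $\QQ_p\to V_s$ that is
nonzero modulo $H_s$, hence a vector $v$ lying in $F^0$. An algebraically trivial cycle
is the image, under a correspondence, of a divisor of degree zero on a curve. So a
relation modulo algebraic equivalence gives such a map from the Kummer extension of
$\QQ_p$ by the Tate module of a Jacobian. This extension has filtration $F^{-1}$ equal to
the whole space. Its class lies in $H^1_e$ \cite[Example~3.11]{BK}, so $1$ has a
Frobenius-invariant lift to $D_{\mathrm{cris}}$. This proves (2).

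For (3), restrict $H$ to a curve through $\bar s$ on which the $t_i$, $i\in I$, are
powers of a parameter, with exponents proportional to $\ord t_i(s)$. We get an
overconvergent $F$-isocrystal that is pure of weight $-1$. The kernel of its local
monodromy has weights at most $-1$ by \cite[Theorem~10.8]{Cr}.
\end{proof}

Call a point of $(S\setminus Z)(\Qb_p)$ \emph{special} if, in some chart, there is a
vector $v$ as in (2). Galois conjugates of special points are special.

\begin{thm}\label{thm:count}
There is a constant $A$ such that, for every $\kappa$ and all $p\geq p_0(\kappa)$, at
most $p^A$ special points have ramification index at most $p^\kappa$.
\end{thm}

The proof takes up the next four sections. It uses two estimates.

\begin{lem}\label{lem:est}
Let $p$ be large.
\begin{enumerate}
\item If $y\in D_I(W)$ and $\ord(t(s)-t(y))\geq p^{-a}$ for an integer $a\geq0$, with $s$
in the residue disc of $y$, then $\ord T(y,s)^{\pm1}\geq-2ca$.
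\item For fixed $J$, the entries of $p^c\Phi$ are congruent modulo $p^J$ to polynomials
of degree $p^{O(1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $a=0$, part (1) follows from the bound on denominators. We may therefore take $y$ to
be a Teichm\"uller point, and use $T(y,s)=\Phi(s)T(\varphi y,\varphi s)\Phi(y)^{-1}$ to
induct on $a$. This is Dwork's argument.

Modulo $p^J$, the Frobenius lifts of two charts are given by rational functions of degree
$O(p)$, and the parallel transport between them involves boundedly many terms. As $p^c\Phi$
is regular on each chart, Proposition~\ref{prop:cris}(1) bounds by $O(p)$ its order of
pole along the complement of the chart in $\Sb$. This gives (2).
\end{proof}

\section{Large primes}

We argue by contradiction along sequences of primes $p\to\infty$. Fix a nonprincipal
ultrafilter, and let $W^*\subset K^*\subset\Kb^*$ be the ultraproducts. An object is
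\emph{internal} if it is an ultraproduct of objects attached to each $p$, and a number is
\emph{standard} if it does not depend on $p$. Constants, including implied ones, are
standard. An element of $\Kb^*$ is \emph{finite} if its valuation is bounded below by a
standard number.

The residue field $k$ of $W^*$ is isomorphic to $\CC$, and we identify the two. Since
$W^*$ is henselian, we may choose a section $k\subset W^*$. A variety or morphism over $k$
is defined over a finitely generated ring, so it lifts to $W$ for almost all $p$. Put
\[
\cO=\{a:\ord a\geq-\epsilon\text{ for all }\epsilon\},\qquad
\fm=\{a:\ord a\geq\epsilon\text{ for some }\epsilon\},
\]
where $a\in\Kb^*$ and $\epsilon>0$ is standard, and let $k'=\cO/\fm$. Let $\KK$ be the
ring of finite elements modulo those whose valuation exceeds every standard number. It is
a complete, algebraically closed, real-valued field. Its residue field is $k'$, which has
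characteristic zero.

For tuples of variables $w$ and $x$, put $B=k[w][[x]]$. Let $\cC\subset B$ consist of the
series $\sum g_\alpha(w)x^\alpha$ for which there are a constant $c$ and a finitely
generated ring $R\subset k$ with
\[
\deg g_\alpha\leq c(|\alpha|+1),\qquad (c|\alpha|)!\,g_\alpha\in R[w].
\]
This ring is stable under differentiation. It contains the entries of $T(y,s)$ and the
affine coordinates of $s$, as functions of $y$ and $x$. A series in $\cC$ gives a
$p$-adic series for almost all $p$, and so can be evaluated at points with $w$ in $\cO$
and $x$ in $\fm$. If it has order at least $\Lambda\geq1$ in $x$, and $\ord x\geq\epsilon$,
then its value has valuation at least $\Lambda\epsilon/2$.

\begin{lem}\label{lem:flat}
The ring $B$ is flat over $\cC$, and $\mathfrak{a}B\cap\cC=\mathfrak{a}$ for every ideal
$\mathfrak{a}$. Suppose that $f_1,\dots,f_l\in k[w]$ and $l>\dim B/\mathfrak{a}B$. Then
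for every $\Lambda_0$ and all large $D$ there is a nonzero polynomial $P$ over $k$, of
degree at most $D$, such that $P(f)$ is congruent modulo $\mathfrak{a}$ to a series of
order at least $\Lambda_0D$ in $x$.
\end{lem}

\begin{proof}
Among monomials $w^\beta x^\alpha$, let the leading one have the smallest $|\alpha|$,
then the largest $|\beta|$, with ties broken lexicographically. Division by finitely many
elements of $\cC$ converges $x$-adically. After enlarging $R$ and $c$, a step that raises
$|\alpha|$ by $j\geq0$ raises $|\beta|$ by at most $cj$, and introduces a denominator
dividing $(cj)!$. So the quotients and the remainder of an element of $\cC$ lie in $\cC$.

Truncating the coefficients in $B$, we see that $\mathfrak{a}B$ has a standard basis
contained in $\mathfrak{a}$. Division shows that this basis generates
$\mathfrak{a}B\cap\cC$. Its syzygies over $B$ are generated by Schreyer's relations, which
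come from division and so have coefficients in $\cC$. Hence $\mathfrak{a}\otimes B\to B$ is
injective, which proves flatness.

Let $a=\dim B/\mathfrak{a}B$, which is also the dimension of the ideal of leading
monomials. Below order $\Lambda_0D$, the remainder of $P(f)$ involves only monomials of
degree $O(D)$ outside that ideal. There are $O(D^a)$ of these, while $P$ has
$\binom{D+l}{l}$ coefficients.
\end{proof}

We say that functions $f=(f_1,\dots,f_l)$ are \emph{thick} on a set $\cX$ if there is a
constant $c$ with the following property. For every $P\in\Kb^*[X_1,\dots,X_l]$ of degree
at most $D$, where $D\geq1$ is standard, some point of $\cX$ has
\[
\ord P(f)\leq\ord P+cD.
\]
Here $\ord P$ is the least valuation of a coefficient. Substituting one block of
variables at a time shows that thickness passes to the powers $\cX^\mu$.

Let $\cC_W$ be the ring of series obtained from those in $\cC$ by substituting elements
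of $W^*$, called parameters, for additional variables of type $w$. Let $\fp\subset\cC_W$ be
a prime ideal with $\fp\cap W^*=0$, and $\cK$ an algebraic closure of the fraction field
of $\cC_W/\fp$. The vector fields in $(w,x)$ with coefficients in $\cK$ that kill $\fp$
induce a space $\cD$ of derivations of $\cK$ over $K^*$. It is closed under brackets. So it
has a commuting basis, as does the subspace that kills any given elements.

Fix $\epsilon>0$. Given finitely many $g_i\in\fp$ and some $\Delta\notin\fp$, we call the
set of points with $w$ in $\cO$, $\ord x\geq\epsilon$, $g_i=0$, and $\Delta\neq0$ a
\emph{test set}.

\begin{prop}\label{prop:dim}
Let $f_1,\dots,f_l\in k[w,x]$.
\begin{enumerate}
\item If the $f_i$ lie in $k[w]$ and are thick on every test set, then $l\leq\dim\cD$.
\item If their values modulo $\fm$ on every test set are Zariski dense in $\Aff^l_{k'}$,
then $df_1,\dots,df_l$ are linearly independent on $\cD$.
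\end{enumerate}
\end{prop}

\begin{proof}
Choose $g_i\in\fp$ whose differentials are independent and cut out $\cD$, and a maximal
Jacobian minor $\Delta\notin\fp$. If the conclusion of (2) fails, also impose the
vanishing of the minors that express this. Let $\cX$ be the resulting test set, and let
$\beta$ be the number of parameters involved. Take $\mu>\beta$. Regard the parameters as
variables again, and let $\mathfrak{a}\subset\cC$ be the ideal of $\cX^\mu$. The $\mu$
copies of $\Delta$ are not zero divisors modulo $\mathfrak{a}$. By flatness they are not
zero divisors modulo $\mathfrak{a}B$. The Jacobian criterion now gives
$\dim B/\mathfrak{a}B\leq\beta+\mu\dim\cD$.

If $l>\dim\cD$, this is less than $\mu l$. Lemma~\ref{lem:flat} then provides, for any
$\Lambda_0$, a polynomial with $\ord P=0$ and $\deg P\leq D$ whose values on $f(\cX)^\mu$
have valuation at least $\Lambda_0D\epsilon/2$. This contradicts thickness.

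In case (2), there is a prime $\mathfrak{q}\supseteq\mathfrak{a}B+(x)$ modulo which the
$\mu l$ functions are algebraically independent. Take an irreducible component of the
completion of $B/\mathfrak{a}B$ at $\mathfrak{q}$. Its ring is finite over a power series
ring whose coefficient field contains these functions. The partial derivatives with
respect to them therefore extend to continuous derivations into its fraction field. So the
functions have differentials of rank $\mu l$ on the tangent space of the equations $g_i$.
As $\Delta\neq0$ on the component, the imposed minors bound this rank by
$\beta+\mu(l-1)$, a contradiction.
\end{proof}

\section{Flat frames}

We now produce thick functions. Let $Y$ be a smooth irreducible affine variety over $k$
with \'etale coordinates $\eta$. Let $\mathcal{M}$ be a free flat bundle on $Y$ that
underlies an admissible variation, and let $G$ be its connected monodromy group. The
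radical of $G$ is unipotent \cite{An}. Hence $G$ has no nontrivial characters. Moreover
every proper subalgebra $\mathfrak{h}\subset\mathfrak{g}$ lies in the Lie algebra of a
proper closed subgroup. Indeed, $\mathfrak{h}$ and its algebraic hull have the same derived
algebra, and $G/[G,G]$ is a vector group.

Let $\BB\subset\BB'$ be concentric internal closed polydiscs in variables $(u,z)$, where
$z$ ranges over the unit polydisc on $\BB$. Suppose that the valuations of their radii
differ by at least $p^{-a}$, with $a$ standard. Let $y\colon\BB'\to Y$ be an analytic map
of the form $\eta(y)=\psi(u)+pz$, and let $\gamma$ be a flat frame of $y^*\mathcal{M}$.
Assume that $y$ and $\gamma^{\pm1}$ are finite on $\BB'$, and that
\begin{equation}\label{eq:generic}
\text{the Gauss valuation of }\textstyle\sum a_if_i(y)\text{ on }\BB
\text{ is infinitesimal}
\end{equation}
whenever the $f_i\in k[Y]$ are linearly independent and $\min\ord a_i=0$.

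The standard part of the Gauss valuation is a real valuation, possibly infinite, on the
finite analytic functions on $\BB'$. In the associated valued field, let $\EE$ be the
subfield generated over $\KK$ by $y$ and $\gamma$.

\begin{prop}\label{prop:thick}
The field $\EE$ has transcendence degree $\dim Y+\dim G$ over $\KK$. Any polynomials in
$y$ and $\gamma^{\pm1}$, with finite coefficients, that are algebraically independent in
$\EE$ are thick on $\BB$.
\end{prop}

\begin{proof}
Call a derivation $\partial$ \emph{bounded} if $\ord\partial f\geq\ord f-c$ for some $c$
and all $f$. The bounded derivations $\partial_j=p^{-1}\partial/\partial z_j$ act on $\EE$
as $\partial/\partial\eta_j$. We will show that every derivation of $\EE$ over $\KK$ is
bounded.

\emph{Step 1: the constants of the completion $\hat\EE$ are $\KK$.} Rescale $\BB$ to the
unit polydisc. By the chain rule, a constant is killed by all partial derivatives in
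$(u,z)$. To any standard precision on $\BB$, a finite function on $\BB'$ is a polynomial of
degree less than $p^{a+1}$. So it suffices to show, for a ratio $f/g$ of such polynomials,
that some scalar $\lambda$ satisfies
\[
\ord(f/g-\lambda)\geq\ord d(f/g)-a.
\]
Normalize $\ord g=0$ and pick a monomial with unit coefficient in $g$. Choose $\lambda$ so
that this monomial does not occur in $f-\lambda g$. If $f-\lambda g\neq0$, scale it to
$f_1$ with $\ord f_1=0$. The reduction of $f_1/g$ is not constant. At a point where $g$ is
a unit, the Taylor series of $f_1/g$ therefore has a unit coefficient in some degree between
$1$ and $p^{a+1}-1$. Differentiating costs at most $p^a$, as required.

It follows that $\EE$ is a Picard--Vessiot extension of $\KK(Y)$. The connection has regular
singularities, so the connected Galois group is $G$. This gives the transcendence degree.

\emph{Step 2: flat lines.} Let $\Omega$ be the completed algebraic closure of $\KK(Y)$.
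Choose a coefficient field $k'\subset\KK$ containing $k$. By \eqref{eq:generic}, the
valuation on $\KK(Y)$ is the Gauss valuation. Hence
$\Omega=\overline{k'(Y)}\mathbin{\hat\otimes}_{k'}\KK$, since this is a complete field with
divisible value group and algebraically closed residue field of characteristic zero.

Let $\mathcal{M}'$ be a tensor construction on $\mathcal{M}$. We claim that every flat line
in $\mathcal{M}'\otimes\Omega$ is algebraic over $\KK(Y)$. The line embeds in the base change
of a simple constituent of $\mathcal{M}'\otimes\overline{k'(Y)}$. Its reduction is a flat line
in that constituent. So the constituent has rank one, and is trivial. The line is thus spanned
by a flat section. Because $k'$ is trivially valued, $\mathbin{\hat\otimes}_{k'}\KK$ is exact.
So this section is a $\KK$-linear combination of flat sections over $\overline{k'(Y)}$, which
proves the claim.

\emph{Step 3: every $f\in\EE\setminus\Omega$ is moved by a bounded derivation
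$\EE\to\hat\EE$ over $\KK(Y)$.} As $f$ has positive distance from $\Omega$, the derivation
$d/df$ is bounded on the linear factors $f-\lambda$, and hence on $\Omega(f)$. A bounded
derivation extends to the completion. It then extends to the algebraic closure with the same
bound, because in residue characteristic zero a finite extension is built from an unramified
one by adjoining radicals. It also extends to a further transcendental element, which it kills,
again by considering linear factors. We obtain a bounded derivation of the completed algebraic
closure of $\EE$ that sends $f$ to $1$. Compose it with the normalized trace to $\hat\EE$, which
has norm one.

\emph{Step 4.} The derivations $\EE\to\hat\EE$ over $\KK(Y)$ form the space
$\mathfrak{g}\otimes\hat\EE$, and $\mathfrak{g}$ commutes with the $\partial_j$. The bounded ones
form a subspace stable under brackets with the $\partial_j$. By Step~1 it equals
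$\mathfrak{h}\otimes\hat\EE$ for a subalgebra $\mathfrak{h}\subseteq\mathfrak{g}_\KK$. Suppose that
$\mathfrak{h}$ lies in the Lie algebra of a proper connected subgroup $G_1$. By Step~3, the fixed
field of $G_1$ lies in $\Omega$. By Chevalley's theorem, $G_1$ is the stabilizer in $G$ of a line
in a tensor construction. The corresponding flat line is defined over the fixed field. By Step~2
it is algebraic over $\KK(Y)$, and so it is fixed by $G$. This contradiction shows that
$\mathfrak{h}=\mathfrak{g}_\KK$, so all derivations are bounded.

Finally, let $f_1,\dots,f_l$ be algebraically independent. We may scale them to have nonnegative
valuation. The derivations $\partial/\partial f_i$ extend to $\EE$ and are bounded. Therefore
$\ord P(f)\leq\ord(\partial^\alpha P)(f)+c|\alpha|$ for all $\alpha$. By Taylor's formula,
$\min_\alpha\ord(\partial^\alpha P)(f)=\ord P$. This is thickness.
\end{proof}

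\section{Ramified points}

\begin{prop}\label{prop:ram}
Let $s$ be an internal special point with ramification index $e\leq p^\kappa$, where $\kappa$ is
standard. Let $o\in\Sb(k)\subset\Sb(W^*)$ be its reduction. Then $t(s)\equiv t(o)$ modulo $\fm$.
\end{prop}

\begin{proof}
Consider the Zariski closure over $k$ of the point of $\Sb(k')$ defined by $s$. We must show that
it is a point. Suppose not. Let $\tilde Y$ be a resolution of it, and let $Y\subseteq D_I$ be a
small affine open subset over which the resolution is an isomorphism.

\emph{A curve through the conjugates.} Let $\varpi$ be a uniformizer of $L=K^*(s)$, with Eisenstein
polynomial $E(u)$. By properness, $s$ lifts to a point of $\tilde Y$ over the valuation ring
$\cO_L/\fm$. Let $o'\in\tilde Y(k)$ be its center, and $\eta$ \'etale coordinates vanishing at $o'$.
Lift further to $s_0\in\tilde Y(\cO_L)$, and write $\eta(s_0)=\psi(\varpi)$, where $\psi$ is a tuple
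of internal polynomials over $W^*$ without constant term. Then $s_0\equiv s$ modulo $\fm$.

For every nonzero $f\in\cO_{\tilde Y,o'}$, the number $\ord f(s_0)$ is infinitesimal. Equivalently,
\begin{equation}\label{eq:slow}
f(\psi(u))\equiv u^j\cdot\text{unit}\pmod p,\qquad j/e\text{ infinitesimal}.
\end{equation}

\emph{The ideal.} Write $U=U_o$. As $U$ is unipotent, it is the stabilizer of a vector $\tau_0$ in
a representation of $\GL(V_o)$. The groups $U_o$ fall into finitely many conjugacy classes, so this
representation is of bounded size. Put $\tau(y)=T(o,y)\tau_0$. This is a single-valued flat section
on the residue disc of $o'$. By Lemma~\ref{lem:est}, we may scale $\tau_0$ by a standard power of
$p$ so that $\tau$ is integral for $\ord\eta\geq1/(2e)$.

For $\eta(y)=\psi(\varpi)+pz$ with $z$ integral, consider the point
\[
\xi(y):\qquad w=(y,\tau(y)),\qquad x=t(s)-t(y).
\]
Let $\fp\subset\cC_W$ be the ideal of series that vanish at $\xi(y)$ for all $z$. It is prime, since
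analytic functions of $z$ form a domain. Every test set contains $\xi(y)$ for all $z$ outside a proper
analytic subset, together with all the conjugates of these points over $K^*$.

\emph{The lower bound.} Let $\eta(y)=\psi(u)+pz$, and take
\[
\BB=\{\ord(u-\varpi)\geq3/e,\ \ord z\geq0\},\quad
\BB'=\{\ord(u-\varpi)\geq2/e,\ \ord z\geq-1/e\}.
\]
Condition \eqref{eq:generic} follows from \eqref{eq:slow}: after clearing denominators,
$\sum a_if_i(\psi(u))$ is an integral series of Weierstrass degree $o(e)$. Also
$f(y)/f(s_0)\equiv1$ modulo $\varpi$ on $\BB'$, for every $f$ as in \eqref{eq:slow}. So if
$o\in D_{I_0}$, the flat frame
\[
\gamma=T(o,y)\exp\sum_{j\in I_0\setminus I}N_j(o)\log\frac{t_j(y)}{t_j(s_0)}
\]
of $V|_Y$ is finite on $\BB'$, and so is its inverse. Let $G$ be the connected monodromy group of
$V|_Y$. We have $\tau=\gamma\tau_0$ and $\dim U\leq d$. By Proposition~\ref{prop:thick}, there is a
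tuple $f$ of at least $\dim Y+\dim G-d$ of the coordinates of $(\eta,\tau)$ that is thick on $\BB$.

We transfer this to the conjugates of $s$. Let $g$ be an analytic function of $y$ that is integral for
$\ord\eta\geq1/(2e)$. Put
\[
\mu(\rho)=\inf\{\ord g(y):\ord E(u)\geq\rho,\ \ord z\geq0\}.
\]
This function is concave. Indeed, $E$ is a finite map of the open unit disc to itself. If $g_i$ are
the coefficients of the characteristic polynomial of $g$ for this map, then $\mu(\rho)$ is the minimum
of the Gauss valuations of the $g_i$ at $\rho$, each divided by $i$. For $\rho\leq1$, the condition on
$u$ is $\ord u\geq\rho/e$. Thus $\mu(1/2)\geq0$, and concavity gives
\begin{equation}\label{eq:Schwarz}
\mu(\kappa+2)\leq(2\kappa+3)\,\mu(1).
\end{equation}
The usual bound for the different is $\ord E'(\varpi)\leq1+\ord e\leq\kappa+1$. So
$\ord E(u)\geq\kappa+2$ forces $u$ to be congruent modulo $p$ to a conjugate of $\varpi$. Hence on
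every test set $g$ takes a value of valuation at most $\mu(\kappa+2)$. On the other hand, $\mu(1)$ is
at most the Gauss valuation of $g$ on $\BB$.

Taking $g=P(f)$ in \eqref{eq:Schwarz} shows that $f$ is thick on every test set. Next take
$g=\prod_j(t_i(y)-a_j)$, where $t_i$ is not constant on $Y$ and the $a_j$ are integral. Then $\mu(1)$
is infinitesimal. So $t_i(s)$ takes infinitely many values modulo $\fm$ on every test set.
Proposition~\ref{prop:dim} now gives
\begin{equation}\label{eq:lower}
\dim\cD\geq\dim Y+\dim G-d,\qquad\cD s\neq0.
\end{equation}

\emph{The upper bound.} From now on $y$, $\tau$, and $s$ denote the corresponding points over $\cK$.
Because $\tau$ is flat, differentiating $\xi(y)$ with respect to $\eta_j$ is given by a polynomial
vector field. It preserves $\fp$ and kills $s$. So $\cD$ is the direct sum of the span of these fields
and the subspace $\cD_0$ that kills $y$, and $\cD_0s\neq0$.

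The field $K^*(y,\tau)$ consists of meromorphic functions on the residue disc of $o'$, so it has no new
constants. By Picard--Vessiot theory, the locus $Q$ of $\tau$ over $\overline{K^*(y)}$ is the closure of
a $G$-orbit. Let $v\in V_o(K^*)$ be the transport of the vector in \eqref{eq:special}. Let $O$ be the
closure of
\[
\{(gv,g\tau_0):\ g\colon V_o\xrightarrow{\sim}V_y,\ g\tau_0\in Q\}.
\]
It has dimension at most $\dim G+d$, and by \eqref{eq:cocycle} it is stable under $U_y$ acting on the
first factor. By \eqref{eq:cocycle} and \eqref{eq:special}, at each point $\xi(y)$ some $g$ satisfies
$g\tau_0=\tau$ and $T(y,s)gv\in F_s\setminus H_s$. This condition is constructible, so it holds over
$\cK$. The same goes for the condition $s\in S\setminus Z$. An element of $\cD_0$ is determined by its
effect on $(s,\tau)$, so Corollary~\ref{cor:rank} gives
\[
\dim\cD\leq\dim Y+\dim G+2d-h.
\]
Together with \eqref{eq:lower} this yields $h\leq3d$, a contradiction.
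\end{proof}

\begin{prop}\label{prop:disc}
There is a constant $C$ such that, for every $\kappa$ and all $p\geq p_0(\kappa)$, each residue disc of
$\Sb$ contains at most $C$ special points with ramification index at most $p^\kappa$.
\end{prop}

\begin{proof}
We begin over $\CC$. Let $o\in\Sb(\CC)$, and let $O\subseteq V_o$ be a $U_o$-stable subvariety of
degree at most $\delta$ and dimension less than $r+2d$. We claim that the condition
\begin{equation}\label{eq:meets}
s\in S\setminus Z,\qquad T(o,s)O\cap(F_s\setminus H_s)\neq\emptyset
\end{equation}
has at most $C$ solutions in a neighborhood of $o$. The neighborhood depends only on $o$, and $C$ depends
on neither $o$ nor $O$.

Take a finite semialgebraic triangulation of $\Sb(\CC)$ compatible with the boundary. On each open simplex
in $S$, flat frames are definable in $\mathbb{R}_{\mathrm{an},\exp}$. Consider the points of the simplex,
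outside $Z$, at which a flat family of such varieties $O$ meets $F\setminus H$. As $\dim O+d-h<0$,
Proposition~\ref{prop:Z} shows that this set is countable. By o-minimality it is finite of bounded size.
A small star-shaped neighborhood of $o$ meets each simplex in a connected set, on which $T(o,s)O$ is flat.
The claim follows.

Now suppose that the proposition fails for some $\kappa$. Since there are finitely many charts, we may work
in one. We obtain $C+1$ internal special points with the same reduction $o$. By
Proposition~\ref{prop:ram}, their coordinates $x=t(s)-t(o)$ lie in $\fm$. Let $V_1\subseteq V_o\otimes K^*$
be the space of vectors fixed by a power of the linearized Frobenius, transported from the Teichm\"uller
point. Let $O$ be the closure of
\[
U_o\cdot\bigcup_\lambda\Bigl(V_1\cap\ker\sum\lambda_iN_i(o)\Bigr),
\]
where $\lambda$ ranges over the tuples for which the intersection has dimension at most $r$. Only the ratios
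of the $\lambda_i$ matter, so $\dim O<r+2d$. By Proposition~\ref{prop:cris}(3), all our points satisfy
\eqref{eq:meets}.

Let $w$ be the coefficients of integral equations for $O$. The hypotheses on $O$, and the statement that
$C+1$ distinct points satisfy \eqref{eq:meets}, form a Boolean combination of equations in $\cC$. These are
polynomial in $w$ and, over $k=\CC$, convergent in $x$. Our solution therefore satisfies a system $g_i=0$,
$\Delta\neq0$ of such series that implies the whole combination. Let $\mathfrak{a}\subset\cC$ be the ideal of
the solution. By Lemma~\ref{lem:flat}, $B/\mathfrak{a}B\neq0$, and $\Delta$ is not a zero divisor in it.
Complete at a maximal ideal, which necessarily contains $x$. There $\Delta$ is not nilpotent modulo the
$g_i$. By the analytic Nullstellensatz the system has complex solutions with $x$ arbitrarily small. This
contradicts the claim.
\end{proof}

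\section{The number of residue discs}

The conjugates over $K$ of a special point lie in its residue disc. So the points in
Proposition~\ref{prop:disc} have ramification index at most $C$, and Theorem~\ref{thm:count} follows from the
next result.

\begin{prop}\label{prop:discs}
The special points with ramification index at most $C$ lie in $p^{O(1)}$ residue discs.
\end{prop}

\begin{proof}
Call an internal set \emph{large} if it has more than $p^a$ elements for every standard $a$. If the statement
fails, the reductions of these points form a large set $\Sigma$ in some $D_I(\Fb)$. For each
$\bar s\in\Sigma$, choose a special point $s$ and a vector $v_s$ as in \eqref{eq:special}.

Among the irreducible subvarieties of $D_I$ over $\Fb$ that have degree $p^{O(1)}$ and contain a large part
of $\Sigma$, choose one, $Y_0$, of least dimension. Then $\dim Y_0>0$, and no proper closed subset of degree
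$p^{O(1)}$ contains a large part of $\Sigma$. Put
\[
m=b+(b+b^2)(d+b^2).
\]
Embed $Y_0$ in $D_I^{m+1}$ by $\bar s\mapsto(\bar s,\sigma\bar s,\dots,\sigma^m\bar s)$. Let $Y$ be the Zariski
closure of its image over $k$, that is, the variety cut out by its equations of standard degree. Removing
subsets of degree $p^{O(1)}$, we may assume that $Y_0$ and $Y$ are smooth and affine, that $Y$ has \'etale
coordinates $\eta$, and that $\Sigma\subseteq Y_0$. Let $G$ be the connected monodromy group on $Y$ of the sum
of the $m+1$ pull-backs of $V|_{D_I}$.

\emph{The ideal.} Let $\mathcal{T}$ be the closed tube of radius $|p|$ around $Y_0$ in the lift of $Y$. It has
a smooth formal model whose special fiber is an affine bundle over $Y_0$, hence irreducible. For
$y=(y_0,\dots,y_m)\in\mathcal{T}$, parallel transport from $y_{j+1}$ to $\varphi(y_j)$ followed by $\Phi$ gives
a map $V_{y_{j+1}}\to V_{y_j}$. The composites are flat isomorphisms $\Psi_j\colon V_{y_m}\to V_{y_j}$, which we
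scale by $p^{cm}$ to make them integral.

For $\bar s\in\Sigma$ put $s_j=\sigma^js$. For a $W^*$-point $y$ of $Y$ above $\bar s$, let $v$ be the transport
of $\sigma^mv_s$ to $y_m$, where $v_s$ is scaled to be integral. Then \eqref{eq:special} gives
\begin{equation}\label{eq:chain}
T(y_j,s_j)\,U_{y_j}\Psi_jv\cap(F_{s_j}\setminus H_{s_j})\neq\emptyset\qquad(0\leq j\leq m).
\end{equation}
Consider the points with $w=(y,\Psi,v)$ and $x_j=t(s_j)-t(y_j)$. They have $\ord x\geq1/C$. Choose an
ultrafilter of large internal subsets of $\Sigma$. Let $\fp\subset\cC_W$ consist of the series that vanish
identically in $y$ for all $\bar s$ in some member of the ultrafilter. This ideal is prime. Every test set
contains, for a large set of $\bar s$, the points given by a dense set of $y$.

\emph{The lower bound.} Parametrize the completion of $Y_0$ at a point by variables $u$, and lift its
coordinates $\eta$ to series $\psi(u)$ over $W^*$. By B\'ezout's theorem, a nonzero element of $k[Y]$ vanishes
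there to order $O(p^m\deg Y_0)$. So for $\rho=p^{-a}$, with $a$ a large standard number, condition
\eqref{eq:generic} holds on $\BB=\{\ord u\geq2\rho,\ \ord z\geq0\}$. By Lemma~\ref{lem:est}(1) there is a flat
frame $\gamma=(\gamma_j)$, finite with finite inverse, on $\BB'=\{\ord u\geq\rho,\ \ord z\geq-\rho\}$. The
matrices $\gamma_j^{-1}\Psi_j\gamma_m$ are constant, and finite with finite inverse. Hence $\gamma$ is determined
by $\Psi$ and $\gamma_m$. By Proposition~\ref{prop:thick}, there is a tuple $f$ of at least $\dim Y+\dim G-b^2$
of the coordinates of $(y,\Psi)$ that is thick on $\BB$.

Let $P$ be a polynomial over $W^*$ of standard degree, and $J$ a standard integer. Consider the set of
$\bar s\in Y_0$ such that $P(f)\equiv0$ modulo $p^J$ at all $W^*$-points above $\bar s$. It is constructible of
degree $p^{O(1)}$. This follows from Lemma~\ref{lem:est}(2), because the operations on Witt vectors of fixed
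length have degree $p^{O(1)}$, and elimination in a fixed number of variables increases degrees polynomially. If
this set contains a large part of $\Sigma$, it is dense in $Y_0$. Then $P(f)$ is divisible by $p^J$ on
$\mathcal{T}$, and so on $\BB$, which maps to $\mathcal{T}$. This proves the inequality that defines thickness on
every test set, for polynomials over $K^*$. As our points $f$ have coordinates in $K^*$, the case of $\Kb^*$
follows by expanding $P$ in powers of a uniformizer.

Next, let $t_i$ be a coordinate that is not constant on $Y_0$. On a large part of $\Sigma$ it takes a large set of
values. The residues of $t_i(s_0),\dots,t_i(s_m)$ are $\theta,\theta^p,\dots,\theta^{p^m}$, with
$\theta=t_i(\bar s)$. A nonzero polynomial of standard degree in these vanishes for only $O(p^m)$ values of
$\theta$. Proposition~\ref{prop:dim} now gives
\begin{equation}\label{eq:lower2}
\dim\cD\geq\dim Y+\dim G-b^2,\qquad \rk d(s_0,\dots,s_m)\geq m+1.
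\end{equation}

\emph{The upper bound.} As before, $\cD$ is the direct sum of the span of the $\partial/\partial\eta_j$, which kill
the $s_j$, and the subspace $\cD_0$ that kills $y$. The field $K^*(y,\Psi)$ consists of meromorphic functions on the
geometrically connected smooth space $\mathcal{T}$, so it has no new constants. The locus of $\Psi$ over
$\overline{K^*(y)}$ is therefore the closure of a $G$-orbit.

Let $\cD_1\subseteq\cD_0$ be the subspace that kills $v$. It has codimension at most $b$. Given $\cD_i$, choose an
index $j$ not yet used, with $\cD_is_j\neq0$ if possible. Call the step \emph{active} in that case. Let
$\cD_{i+1}\subseteq\cD_i$ be the subspace that kills $s_j$ and $\Psi_j$. The active steps come first, and the last
space is zero.

Let $Q_j$ be the locus of $\Psi_j$ over the algebraic closure of the field generated over $K^*$ by $y$ and the
$\Psi_{j'}$ already used. Then $\sum\dim Q_j\leq\dim G$. At a step that is not active,
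$\dim\cD_i/\cD_{i+1}\leq\dim Q_j$. At an active step, apply Corollary~\ref{cor:rank} to the closure of
$\{(g\Psi v,\Psi):g\in U_{y_j},\ \Psi\in Q_j\}$. This is allowed because \eqref{eq:chain} holds over $\cK$. We get
\[
\dim\cD_i/\cD_{i+1}\leq\dim Q_j+2d-h\leq\dim Q_j-1.
\]
If there are $\alpha$ active steps, it follows that $\dim\cD\leq\dim Y+b+\dim G-\alpha$. So $\alpha\leq b+b^2$ by
\eqref{eq:lower2}. After the active steps, every $s_j$ is killed. Hence
\[
\rk d(s_0,\dots,s_m)\leq b+\alpha(d+b^2)\leq m,
\]
which contradicts \eqref{eq:lower2}.
\end{proof}

\section{The locus of relations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A$ be as in Theorem~\ref{thm:count}, and put $\kappa=A+1$. Suppose that the cycles are dependent at a point of
$(S\setminus Z)(\Qb)$ of degree $q$ over $\QQ$. Choose a prime with $q^{1/\kappa}\leq p\leq2q^{1/\kappa}$. If $q$ is
large, then $p\geq p_0(\kappa)$. The $q$ conjugates of the point in $S(\Qb_p)$ are special, with ramification index at
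most $q\leq p^\kappa$. So $q\leq p^A\leq2^Aq^{A/(A+1)}$, and $q$ is bounded. Applying Theorem~\ref{thm:count} once
more, for a single large prime, shows that there are only finitely many such points.

A relation at a complex point that is not algebraic spreads out over a dense open subset of its Zariski closure over
$\Qb$. That closure has positive dimension, and so it lies in $Z$. We may therefore take the complement of $Z$ and of a
finite set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Griffiths}]
Let $H'$ be the vanishing cohomology of the smooth members of $|aL|$. For $a\gg0$ its monodromy is Zariski dense in the
symplectic group, and independent primitive classes have independent normal functions
\cite[Chapters~3 and~8]{Vo}. By Green's infinitesimal Torelli theorem \cite{Gre}, the period map is an immersion
transversally to the orbits of the connected linear group $\Aut^0(M,L)$. This group acts trivially on Chow groups. So
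it suffices to treat a general slice $S$ transversal to its orbits, and (a) and (b) hold on $S$.

Put $\ell=(aL)^{2n}/(2n)!$. Then $d\leq(1+o(1))\ell$. By Riemann--Roch, the Hodge numbers of $H'$ are asymptotic to
$\ell$ times the Eulerian numbers of order $2n$. These are $1,11,11,1$ for $n=2$, and $1,57,302,302,57,1$ for $n=3$,
and the second one increases with $n$. Thus $\rk(H'/F^0)\geq(12-o(1))\ell$. For $n\geq3$ we also have
$\rk(H'/F^{-1})\geq(58-o(1))\ell$. Since $r$ is fixed, Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Ceresa}]
Let $S$ be a generically finite cover of $\mathcal{M}_g$ that carries a universal curve with a section. Let $H'$ be the
primitive quotient of the third homology of the Jacobian. Condition (a) is classical, and (b) holds by \cite{Ce}; see
also \cite{Ha}. The rank of $H'/F^{-1}$ is $\binom g3$, which is at least $3(3g-3)+1$ for $g\geq9$.
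\end{proof}

\end{document}
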